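\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\st}{{\ast}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Structural stability without hyperbolicity}
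\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct forced dynamical systems that are structurally stable in a
finite smoothness class although they act on the fibres by isometries.
For $d\ge2$ there are finitely many rotations of the $d$-sphere, and an
aperiodic order in which to compose them, such that every small $C^r$
perturbation of the rotations, conservative or not, gives a differentiably
conjugate system. Hence the analogue of the $C^r$ stability conjecture for
forced systems is false for large $r$, and Avila's density theorem for
positive Lyapunov exponents does not extend to cocycles of area-preserving
maps. We determine the compact connected isometry groups for which this
rigidity occurs. As an application, every closed manifold of dimension
$n\ge4$ carries a diffeomorphism with a minimal set that persists under all
small $C^r$ perturbations and keeps $n-2$ zero Lyapunov exponents.
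\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Structural stability}

This article concerns the relation between structural stability and
hyperbolicity in high regularity.

A diffeomorphism of a closed manifold is \emph{$C^r$ structurally stable} if
it is topologically conjugate to all diffeomorphisms in some $C^r$
neighbourhood. The stability conjecture of Palis and Smale \cite{PS} asserts
that this forces the non-wandering set to be hyperbolic. Ma\~n\'e
\cite{Mane} proved it for $r=1$. For $r\ge2$ it is, as far as we know, still
open; see Pujals \cite{Pujals} for a discussion.

The same principle can be tested in two neighbouring settings. The first is
that of \emph{forced systems}. Here one fixes a homeomorphism $\sigma$ of a
compact space $X$, considers skew products
$(x,\xi)\mapsto(\sigma x,f_x(\xi))$ on $X\times M$, and perturbs only the
fibre maps $f_x$. When $X$ is a point, this is the classical setting. The
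second is that of a single invariant set. A hyperbolic set has a unique
continuation for all nearby maps, and one can ask whether a minimal set with
this property must be hyperbolic, at least after a small perturbation. KAM
theory, the usual source of persistence without hyperbolicity, does not
answer these questions, because it requires the perturbation to preserve some
structure or to be corrected by adjusting parameters.

We show that the principle fails in both settings when $r$ is large. Below,
$\sigma$ is the left shift.

\begin{introtheorem}\label{thm:sphere}
Let $d\ge2$. There are an integer $r$, a finite family of rotations
$R_a\in SO(d+1)$, $a\in\cA$, and an infinite minimal subshift
$X\subset\cA^{\bZ}$ with the following property. If $f_a$, $a\in\cA$, are
diffeomorphisms of $\bS^d$ sufficiently $C^r$-close to the $R_a$, then there
are $C^2$ diffeomorphisms $H_x$, depending continuously on $x\in X$, such that
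\[
 f_{x_0}=H_{\sigma x}\circ R_{x_0}\circ H_x^{-1}\qquad\text{for all }x\in X.
\]
If the $f_a$ are $C^\infty$, so are the $H_x$. The same holds for small
H\"older perturbations $f_x$ that depend on the whole sequence $x$.
\end{introtheorem}

The skew product in Theorem~\ref{thm:sphere} is structurally stable, yet it
is minimal and neither expands nor contracts any tangent vector. By placing
it over a horseshoe we obtain a statement about ordinary diffeomorphisms.

\begin{introtheorem}\label{thm:diffeo}
For every $n\ge4$ there is an integer $r$ with the following property. Every
closed $n$-manifold carries a $C^\infty$ diffeomorphism $F$ with a minimal
set $\Lambda$, which is a Cantor set of embedded $(n-2)$-spheres, such that
for every $G$ sufficiently $C^r$-close to $F$:
\begin{enumerate}
\item There is a unique continuous map $\iota_G$ on $\Lambda$, uniformly
close to the inclusion, with $G\circ\iota_G=\iota_G\circ F$. It is an
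embedding, it restricts to a $C^2$ embedding on each sphere, and it tends to
the inclusion as $G\to F$.
\item The derivatives of $G^j$, $j\in\bZ$, along the spheres of
$\iota_G(\Lambda)$ are uniformly bounded. In particular, every ergodic
measure on $\iota_G(\Lambda)$ has at least $n-2$ zero Lyapunov exponents.
\end{enumerate}
\end{introtheorem}

These results do not decide the Palis--Smale conjecture itself, since
Theorem~\ref{thm:diffeo} concerns $\Lambda$ and not the whole non-wandering
set of $F$.

\subsubsection{Cocycles and local rigidity}
Let $M$ be a closed connected Riemannian manifold of positive dimension. We
embed it in a Euclidean space $E$ and write $\norm{\cdot}_s$ for the $C^s$
norm of maps $M\to E$. Let $X\subset\cA^\bZ$ be a subshift. For a family
$u=(u_x)_{x\in X}$ of such maps, put $\norm{u}_s=\sup_x\norm{u_x}_s$ and
\begin{gather*}
 \var_m u=\sup\{\norm{u_x-u_y}_0 : x_i=y_i\text{ for }|i|\le m\},\\
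 \omega_s(u)=\sup_{m\ge0}\,(m+1)^s\var_m u,\qquad
 |u|_s=\norm{u}_s+\omega_s(u).
\end{gather*}
The norm $|\cdot|_s$ is dominated by the norm of H\"older maps
$X\to C^s(M,E)$ of any fixed exponent.

A \emph{$C^r$ cocycle} is a family $f=(f_x)_{x\in X}$ of $C^r$
diffeomorphisms of $M$ with $|f|_r<\infty$. Isometries $R_a$, $a\in\cA$,
define the \emph{step cocycle} $R=(R_{x_0})_{x\in X}$.

\begin{definition}
The cocycle $R$ is \emph{$C^r$ locally rigid} if for every $C^r$ cocycle $f$
with $|f-R|_r$ small enough there is a continuous family $H=(H_x)_{x\in X}$
of $C^2$ diffeomorphisms with
\begin{equation}\label{eq:conj}
 H_{\sigma x}\circ R_{x_0}=f_x\circ H_x\qquad\text{for all }x\in X,
\end{equation}
and $\norm{H-\id}_2\to0$ as $|f-R|_r\to0$.
\end{definition}

If the maps are composed in random order, there is an obstruction to
rigidity, which Dolgopyat and Krikorian identified.

\begin{theorem}[\cite{DK}]
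Let $d\ge2$, let finitely many rotations $R_a$ generate a dense subgroup of
$SO(d+1)$, and let $f_a$ be sufficiently small smooth perturbations of them.
Then the $f_a$ are simultaneously conjugate to rotations if and only if the
associated random walk has zero Lyapunov exponents.
\end{theorem}

DeWitt \cite{DeWitt} extended this to other isotropic manifolds. Fisher and
Margulis \cite{FM} proved that isometric actions of groups with property (T)
are locally rigid among actions of the same group. We prove the following
criterion, which contains Theorem~\ref{thm:sphere}.

\begin{introtheorem}\label{thm:criterion}
Let $K$ be a compact connected group of isometries of $M$. The following are
equivalent.
\begin{enumerate}
\item No nonzero smooth vector field on $M$ is $K$-invariant.
\item For some $r$, there is a $C^r$ locally rigid step cocycle with values
in $K$ over some subshift.
\end{enumerate}
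If they hold, the subshift can be taken infinite and minimal.
\end{introtheorem}

This differs from the earlier rigidity theorems in two respects:
\begin{itemize}
\item The perturbed maps need not satisfy any group relation, preserve a
volume, or have zero exponents. Only smallness is assumed.
\item The acting group is $\bZ$. Rigidity comes from the order of
composition, which is chosen once and serves for all perturbations.
\end{itemize}
In exchange, the conjugacy depends on the point of the base.

\subsubsection{Lyapunov exponents}
Avila \cite[Problem~1.1]{Avila} considered the question of whether, over a
fixed base, a cocycle with zero exponent can be approximated by one with
positive exponent. He proved that it can for $SL(2,\bR)$ cocycles, over every
non-periodic base and in all the usual regularity classes. Xu \cite{Xu}
extended this to symplectic matrices.

Avila's motivation was the corresponding problem for area-preserving maps, so
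it is natural to ask his question for cocycles of area-preserving surface
diffeomorphisms. Over a one-point base, Berger and Turaev \cite{BT} showed
that a map with an elliptic fixed point can be $C^\infty$-approximated by
maps with positive metric entropy. Over a general base the answer is
negative.

\begin{introtheorem}\label{thm:area}
Over some infinite minimal subshift, the space of H\"older cocycles of
$C^\infty$ area-preserving diffeomorphisms of $\bS^2$ contains a nonempty
open set of cocycles whose fibre Lyapunov exponents vanish at every point.
\end{introtheorem}

Zero exponents are already known to survive perturbation when the invariant
measure may be chosen anew for each perturbation. One zero exponent was
obtained in this way by Gorodetski, Ilyashenko, Kleptsyn and Nalsky
\cite{GIKN,KN}; see also \cite{BBD2}. Several were obtained by Bochi, Bonatti
and D\'iaz \cite{BBD1} for open sets of step skew products, and by Wang and
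Zhang \cite{WZ} for certain $C^1$-generic diffeomorphisms. Outside the
conservative setting, we are not aware of an earlier open set of
diffeomorphisms with a multiple zero exponent. In Theorem~\ref{thm:diffeo},
moreover, the measures live on one fixed minimal system.

\subsubsection{Renormalisation}
To first order, the error of a long composition is a sum of rotated copies of
the errors of its factors. For each large $N$ we construct a substitution
$\zeta$, with words of length polynomial in $N$, that has two properties. The
word $\zeta(a)$ represents almost the same isometry as the letter $a$. Also,
at all frequencies up to $N$, the first-order errors of the words $\zeta(a)$
are removed, up to an exponentially small remainder, by a single change of
coordinates.

Passing from letters to words therefore roughly squares the error, at the
price of a power of $N$. We repeat this with $N$ replaced by $N^{3/2}$, and
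take for $X$ the set of sequences that can be decomposed into words at every
level.

\subsubsection{Related work}
Cancelling errors by conjugating with group elements, and then concatenating
the resulting sequences, is the idea of dynamical decoupling and dynamically
corrected gates in quantum control \cite{VK,KLV}. Bouland and Giurgica-Tiron
\cite{BG} build approximate inverses of matrices from imperfect gates; our
identity \eqref{eq:negate} serves the same purpose for vector fields. The
average in Section~\ref{sec:subproof} is the one used to correct almost
homomorphisms of compact groups \cite{GKR,Kazhdan}. The proof of
Lemma~\ref{lem:design} adapts the topological argument of Bondarenko,
Radchenko and Viazovska \cite{BRV}. The final iteration is of Nash--Moser
type, as in \cite{DK}.

\section{Preliminaries}

\subsection{Notation and basics}\label{sec:notation}

Let $M$ and $K$ be as in Theorem~\ref{thm:criterion}, and let $d=\dim M$.
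Unless stated otherwise, we assume:
\begin{equation}\label{eq:N}
 \text{no nonzero smooth vector field on $M$ is $K$-invariant.}
\end{equation}
Invariant smooth functions separate the orbits of $K$ and have invariant
gradients, so $K$ acts transitively. Central elements of the Lie algebra
$\mathfrak k$ give invariant vector fields, so $\mathfrak k$ has trivial
centre and $\mathfrak k=[\mathfrak k,\mathfrak k]$. We give $K$ a
bi-invariant Riemannian metric and the Haar probability measure.

By the Mostow--Palais theorem, we can choose the embedding $M\subset E$ so
that $K$ acts by orthogonal maps of $E$. We use the induced metric on $M$,
and set $\norm{u}_s=\max_{j\le s}\sup|\nabla^ju|$ for integers $s\ge0$. These
norms do not change when $u$ is composed on either side with an element of
$K$. We write
\[
 k\cdot u=k\circ u\circ k^{-1},\qquad\text{so that}\qquad
 k\circ(\id+u)\circ k^{-1}=\id+k\cdot u .
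\]
Vector fields are regarded as maps $M\to E$. On them, this action is the
push-forward.

Fix a finite family $(R_a)_{a\in\cA_0}$ of distinct nontrivial elements of
$K$ that is closed under inversion and generates a dense subgroup. Add a
letter $\st$ with $R_\st=1$, and put $\cA=\cA_0\cup\{\st\}$. For a word
$w=a_1\dots a_\ell$ of length $|w|=\ell$, and for a cocycle $f$, we write
\[
 R_w=R_{a_\ell}\cdots R_{a_1},\qquad
 f^{(j)}_x=f_{\sigma^{j-1}x}\circ\dots\circ f_x .
\]

The constants $C$ and $c$ depend only on $M$, $K$ and the $R_a$, and $C_s$
may also depend on $s$. They may change from line to line. For $k,k'\in K$ we
have
\begin{equation}\label{eq:lip}
 \norm{k\cdot u-k'\cdot u}_0\le C\dist(k,k')\norm{u}_1,\qquad
 \norm{k-k'}_s\le C_s\dist(k,k').
\end{equation}

\subsection{Long compositions}

We use two standard inequalities \cite[Section II.2]{Hamilton}. For $s\ge1$,
$0\le j\le s$, and $g:M\to M$ with $\norm{g}_1\le C$,
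\begin{align}
 \norm{u}_j&\le C_s\norm{u}_0^{1-j/s}\norm{u}_s^{j/s},\label{eq:interp}\\
 \norm{u\circ g}_s&\le C_s\bigl(\norm{u}_s+\norm{u}_1\norm{g-\id}_s\bigr).
 \label{eq:tame}
\end{align}
The constants in the next lemma do not depend on the number of factors.

\begin{lemma}\label{lem:comp}
\leavevmode
\begin{enumerate}
\item Let $g_i=\id+u_i$, $1\le i\le\ell$, be maps $M\to M$ with
$\delta:=\sum_i\norm{u_i}_1\le1$, and write
$g_\ell\circ\dots\circ g_1=\id+U$. Then
\[
 \norm{U}_s\le C_s\sum_i\norm{u_i}_s,\qquad
 \Bigl\lVert U-\sum_iu_i\Bigr\rVert_0\le C\delta^2 .
\]
\item Let $h$ be the time-one map of a smooth vector field $b$ with
$\norm{b}_1\le1$. Then
\[
 \norm{h^{\pm1}-\id}_s\le C_s\norm{b}_s,\qquad
 \norm{h^{\pm1}-\id\mp b}_0\le C\norm{b}_1^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G_i=g_i\circ\dots\circ g_1=\id+U_i$, so that
$U_i=U_{i-1}+u_i\circ G_{i-1}$. Then $\norm{U_i}_0\le\sum_j\norm{u_j}_0$, and
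the derivative of $G_i$ has norm at most $\prod_j(1+\norm{u_j}_1)\le e$. For
$s\ge1$, inequality \eqref{eq:tame} gives
\[
 \norm{U_i}_s\le(1+C_s\norm{u_i}_1)\norm{U_{i-1}}_s+C_s\norm{u_i}_s .
\]
Iterating this proves the first bound. The second follows by summing
$\norm{u_i\circ G_{i-1}-u_i}_0\le C\norm{u_i}_1\delta$.

For (ii), the flow satisfies $h_t-\id=\int_0^tb\circ h_\tau\,d\tau$, and
$\norm{h_t}_1\le C$ for $|t|\le1$. The first bound follows from
\eqref{eq:tame} and Gr\"onwall's inequality. The second follows from
$\norm{b\circ h_\tau-b}_0\le C\norm{b}_1\norm{b}_0$.
\end{proof}

\section{Averaging over the group}

From now on, $N$ is a large real number.

\subsection{Vector fields of bounded frequency}

Let $V_N$ be the span of the eigenfields of the connection Laplacian
$\nabla^*\nabla$ on $TM$ with eigenvalue at most $N^2$. This space is
$K$-invariant, and $\dim V_N\le CN^d$ by Weyl's law. We denote the
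representation of $K$ on $V_N$ by $\pi$. It is orthogonal for the $L^2$ inner
product. An element $Y\in\mathfrak k$ acts by a first-order differential
operator, so the operator norm of $d\pi(Y)$ is at most $CN|Y|$.

For $u:M\to E$, let $u^\top$ be its component tangent to $M$, and let $P_Nu$
be the orthogonal projection of $u^\top$ onto $V_N$.

\begin{lemma}\label{lem:smooth}
We have $\norm{P_Nu}_s\le C_sN^d\norm{u}_s$. If $\id+u$ maps $M$ to $M$ and
$s\ge d$, then
\[
 \norm{u-P_Nu}_0\le C\norm{u}_0^2+C_sN^{d-s}\norm{u}_s .
\]
\end{lemma}

\begin{proof}
The Sobolev norm $\norm{v}_{H^s}$ is equivalent to
$\norm{(1+\nabla^*\nabla)^{s/2}v}_{L^2}$, and
$H^{s+d}\subset C^s\subset H^s$. This gives the first bound, and also
$\norm{u^\top-P_Nu}_0\le C_sN^{d-s}\norm{u}_s$. For $\xi,\xi'\in M$, the
component of $\xi'-\xi$ normal to $M$ at $\xi$ has length at most
$C|\xi'-\xi|^2$. Hence $\norm{u-u^\top}_0\le C\norm{u}_0^2$.
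\end{proof}

\subsection{Exact averages}

A composition can only add errors. The following lemma will allow us to
multiply them by real numbers.

\begin{lemma}\label{lem:design}
For every $t\in[-1,1]$ there are $g_1,\dots,g_J\in K$, with $N\le J\le N^c$,
such that
\[
 \sum_{j=1}^J\pi(g_j)=t\,\mathrm{Id}_{V_N}.
\]
\end{lemma}

\begin{proof}
Let $\cF\subset L^2(K)$ be the real span of the matrix coefficients of $\pi$.
We must achieve $\sum_j\chi(g_j)=t\chi(1)$ for all $\chi\in\cF$. By
\eqref{eq:N}, all functions in $\cF$ have mean zero.

The space $\cF$ is translation invariant, so its reproducing kernel is
constant on the diagonal. Therefore
$\sup|\phi|\le(\dim\cF)^{1/2}\norm{\phi}_{L^2}$ for $\phi\in\cF$, where
$\dim\cF\le(\dim V_N)^2$. A left-invariant vector field $Y$ acts
skew-symmetrically on $\cF$, with eigenvalues among those of $d\pi(Y)$, and
hence with norm at most $CN|Y|$. So there is $A\le N^c$ that bounds the value,
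the gradient and the Hessian of every $\phi$ in the unit ball of $\cF$.

For every $J$ there are points $k_1,\dots,k_J\in K$ such that
\[
 \Bigl|\frac1J\sum_j\psi(k_j)-\int_K\psi\Bigr|
 \le CJ^{-\kappa}\Lip(\psi),\qquad \kappa=\frac1{1+\dim K},
\]
for all Lipschitz $\psi$. To find them, divide $K$ into $O(J^{1-\kappa})$
sets of diameter at most $J^{-\kappa}$ and round their masses to multiples of
$1/J$.

For $\phi$ in the unit ball of $\cF$, put
\[
 g_j(\phi)=\exp_{k_j}\bigl(A^{-1}\nabla\phi(k_j)\bigr),\qquad
 \psi=\phi+\frac{|\nabla\phi|^2}{2A}.
\]
Then $\Lip(\psi)\le2A$, and Taylor's formula gives
$\phi(g_j(\phi))\ge\psi(k_j)$. Let $\lambda_1>0$ be the first nonzero
eigenvalue of the Laplacian on the connected manifold $K$. If
$\norm{\phi}_{L^2}=1$, then $\int\psi\ge\lambda_1/(2A)$. Taking for $J$ a
large enough power of $\lceil N\rceil$, we obtain
\[
 \sum_j\phi(g_j(\phi))\ge J\Bigl(\frac{\lambda_1}{2A}-CAJ^{-\kappa}\Bigr)
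 >A\ge t\phi(1).
\]
Define a continuous vector field $\Theta$ on the unit ball of $\cF$ by
\[
 \langle\Theta(\phi),\chi\rangle=\sum_j\chi(g_j(\phi))-t\chi(1),
 \qquad\chi\in\cF.
\]
We have shown that $\Theta$ points outwards on the boundary. By Brouwer's
theorem it vanishes at some $\phi$, and the points $g_j(\phi)$ are as
required.
\end{proof}

\subsection{Short words}

The next lemma is the Solovay--Kitaev theorem for $K$. We recall the usual
proof; see \cite{DN}.

\begin{lemma}\label{lem:SK}
There is a Borel map $k\mapsto w(k)$ from $K$ to the words over $\cA_0$ such
that $w(k)$ contains every letter of $\cA_0$,
\[
 |w(k)|\le N^c\qquad\text{and}\qquad \dist(R_{w(k)}^{-1},k)\le e^{-N}.
\]
\end{lemma}

\begin{proof}
Let $L(\eta)<\infty$ be the least $\ell$ such that the products of at most
$\ell$ generators are $\eta$-dense in $K$. Choose a basis of $\mathfrak k$
consisting of brackets. By the Baker--Campbell--Hausdorff formula, an element
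within $\eta$ of the identity is within $C\eta^{3/2}$ of a product of
$\dim K$ commutators $yy'y^{-1}y'^{-1}$, with $y,y'$ within $C\eta^{1/2}$ of
the identity. At such points the commutator map has derivative
$O(\eta^{1/2})$. So replacing each $y,y'$ by an $\eta$-approximation changes
the product by at most $C\eta^{3/2}$.

Apply this to the error left by a first $\eta$-approximation of an arbitrary
element of $K$. Since the generating set is closed under inversion, we get
$L(\eta^{5/4})\le(1+4\dim K)L(\eta)$ for small $\eta$. Hence
$L(e^{-N})\le N^c$. For each $k$, take the first suitable word of at most
this length in a fixed ordering. Then prepend, for every $a\in\cA_0$, the
letter $a$ followed by the letter of $R_a^{-1}$.
\end{proof}

\section{Self-correcting substitutions}

\subsection{First-order errors}

Let $w=a_1\dots a_\ell$ be a word, and put $Q_i=R_{a_1\dots a_{i-1}}$. For
maps $f_i=R_{a_i}\circ(\id+u_i)$ of $M$ we have the identity
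\begin{equation}\label{eq:factor}
 f_\ell\circ\dots\circ f_1
 =R_w\circ(\id+Q_\ell^{-1}\cdot u_\ell)\circ\dots\circ(\id+Q_1^{-1}\cdot u_1).
\end{equation}
In view of Lemma~\ref{lem:comp}, this leads to the following definition. For
$\bv=(v_a)_{a\in\cA}\in V_N^{\cA}$ we write
$\norm{\bv}_s=\max_a\norm{v_a}_s$.

\begin{definition}
The \emph{first-order error} of $w$ is the linear map
$D_w:V_N^\cA\to V_N$ given by
\[
 D_w\bv=\sum_{i=1}^\ell Q_i^{-1}\cdot v_{a_i}.
\]
\end{definition}

Note that $\norm{D_w\bv}_s\le|w|\,\norm{\bv}_s$ for every $s$.

\begin{theorem}\label{thm:sub}
There is an integer $c\ge1$ such that, for all large $N$, there are distinct
words $\zeta(a)$, $a\in\cA$, and a linear map $B:V_N^\cA\to V_N$ with the
following properties.
\begin{enumerate}
\item We have $\zeta(a)=\st\,q\,w_a\,q\,\st$, where the word $q$ does not
depend on $a$, contains every letter and has length at least $N$. The word
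$\st\st$ does not occur in $\zeta(a)$.
\item We have $|\zeta(a)|\le N^c$, and $\norm{B\bv}_s\le N^c\norm{\bv}_s$ for
all $s$ and $\bv$.
\item We have $\dist(R_{\zeta(a)},R_a)\le e^{-N/2}$, and for all $\bv$,
\[
 \norm{D_{\zeta(a)}\bv-B\bv+R_a^{-1}\cdot B\bv}_0\le e^{-N/2}\norm{\bv}_1 .
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:sub}}\label{sec:subproof}

Let $W=\Hom(V_N^\cA,V_N)$, so that $\dim W\le N^c$. We make $K\times W$ into
a group by setting
\[
 (k,D)(k',D')=(kk',\,D+\pi(k)D').
\]
The map $w\mapsto(R_w^{-1},D_w)$ turns concatenation into multiplication.

It is convenient to treat the approximations of Lemma~\ref{lem:SK} as exact
at first. Put $D(k)=D_{w(k)}$. We introduce a symbol $[k]$ for every
$k\in K$, with \emph{value} $(k,D(k))$, and we give the symbol $\st$ the
value $(1,D_\st)$. An \emph{expression} is a finite sequence of symbols, and
its value is the product of their values. A \emph{loop} is an expression
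$\mathsf u$ whose value has the form $(1,e(\mathsf u))$. The function $e$ is
additive under concatenation of loops.

\begin{lemma}\label{lem:scale}
Let $\mathsf u$ be a loop with $m\ge1$ symbols, and let $t\in[-1,1]$. There
are loops $\mathsf u^-$ and $\mathsf u^{\langle t\rangle}$, each with at most
$N^cm$ symbols, such that $e(\mathsf u^-)=-e(\mathsf u)$ and
$e(\mathsf u^{\langle t\rangle})=t\,e(\mathsf u)$.
\end{lemma}

\begin{proof}
For each $t$, fix $g_1,\dots,g_J$ as in Lemma~\ref{lem:design}, and define the
loops
\[
 \mathsf C_t(\mathsf u)=\prod_{j=1}^J[g_j]\,\mathsf u\,[g_j^{-1}],\qquad
 \mathsf z_t=\prod_{j=1}^J[g_j][g_j^{-1}].
\]
The group law gives
$e([g]\,\mathsf u\,[g^{-1}])=\pi(g)e(\mathsf u)+e([g][g^{-1}])$. Summing over
$j$, we get
\[
 e(\mathsf C_t(\mathsf u))=t\,e(\mathsf u)+e(\mathsf z_t).
\]
The last term is the error of the conjugating symbols themselves. For $t=-1$
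it can be made to cancel itself: the loop
$\mathsf u^-=\mathsf C_{-1}(\mathsf u\,\mathsf z_{-1})$ satisfies
\begin{equation}\label{eq:negate}
 e(\mathsf u^-)=-e(\mathsf u)-e(\mathsf z_{-1})+e(\mathsf z_{-1})
 =-e(\mathsf u).
\end{equation}
Now take $\mathsf u^{\langle t\rangle}=\mathsf C_t(\mathsf u)\,(\mathsf z_t)^-$.
The bound on the number of symbols follows from $J\le N^c$.
\end{proof}

We define
\[
 B=\int_KD(g)\,dg.
\]
Since $|w(g)|\le N^c$, the map $B$ satisfies the bound in (ii).

\begin{lemma}\label{lem:average}
For every $k\in K$ there is an expression $\mathsf v_k$ with value
$(k,\,B-\pi(k)B)$. It has at most $N^c$ symbols, none of which is $\st$.
\end{lemma}

\begin{proof}
For $g\in K$ consider the loop
\[
 \mathsf p_g=[k][g][(kg)^{-1}]\,\bigl([kg][(kg)^{-1}]\bigr)^- .
\]
The two terms $\pi(kg)D((kg)^{-1})$ cancel, and we find
\[
 e(\mathsf p_g)=D(k)+\pi(k)D(g)-D(kg).
\]
As a function of $g$, this takes finitely many values in $W$. By invariance
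of the Haar measure, its mean is $D(k)+\pi(k)B-B$. Carath\'eodory's theorem
expresses the mean as a convex combination $\sum_it_i\,e(\mathsf p_{g_i})$
with at most $1+\dim W$ terms. The expression
\[
 \mathsf v_k=\Bigl(\prod_i\mathsf p_{g_i}^{\langle-t_i\rangle}\Bigr)[k]
\]
then has the required value and length. The operations of
Lemma~\ref{lem:scale} add only symbols of the form $[g]$, so $\st$ does not
occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The symbol $\st$ is a loop. Let $\mathsf q=\st^-$. Both $\st\,\mathsf q$ and
$\mathsf q\,\st$ have value $(1,0)$, so
\begin{equation}\label{eq:expr}
 \st\;\mathsf q\;\mathsf v_{R_a^{-1}}\;\mathsf q\;\st
 \qquad\text{has value}\qquad\bigl(R_a^{-1},\,B-\pi(R_a^{-1})B\bigr).
\end{equation}
Let $\zeta(a)$ be the word obtained from this expression by replacing each
$[k]$ by $w(k)$. Its length is at most $N^c$, which completes (ii).

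The expression $\mathsf q$ consists of $J\ge N$ blocks
$[g_j]\,\st\,\mathsf z_{-1}\,[g_j^{-1}]$. Each $w(k)$ contains all the letters
of $\cA_0$ and no other letter. This proves (i).

For (iii), let the symbols in \eqref{eq:expr} have values $(k_i,D_i)$,
$1\le i\le m$, where $m\le N^c$. Their product is
\[
 \Bigl(k_1\cdots k_m,\ \sum_i\pi(k_1\cdots k_{i-1})D_i\Bigr).
\]
The pair $(R_{\zeta(a)}^{-1},D_{\zeta(a)})$ is given by the same formula,
with the same $D_i$ and with each $k_i$ moved by at most $e^{-N}$. So the
first components differ by at most $me^{-N}$. By \eqref{eq:lip}, the second
components, applied to $\bv$, differ in $C^0$ by at most
$Cm^2N^ce^{-N}\norm{\bv}_1$. This proves (iii) for large $N$. Finally, the
words $\zeta(a)$ are distinct by (iii), because the $R_a$ are distinct.
\end{proof}

\subsection{The subshift}\label{sec:subshift}

Let $\zeta$ be as in Theorem~\ref{thm:sub}. We extend it to words and
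sequences by concatenation, with $\zeta(x_0)$ starting at position $0$ of
$\zeta(x)$. For a subshift $X'$, define the subshift
\[
 \zeta[X']=\{\sigma^j\zeta(x):x\in X',\ 0\le j<|\zeta(x_0)|\}.
\]
In $\zeta(x)$, the word $\st\st$ occurs exactly at the junctions of the
blocks $\zeta(x_i)$, and each block determines its letter. So the pair
$(x,j)$ is uniquely determined by the point $\sigma^j\zeta(x)$ and depends
continuously on it.

Let $N_0$ be large, put $N_{n+1}=N_n^{3/2}$, and let $\zeta_n$ be the
substitution for $N=N_n$. Define
\[
 X_n=\bigcap_{m\ge n}\zeta_n[\zeta_{n+1}[\cdots\zeta_m[\cA^\bZ]\cdots]],
 \qquad X=X_0 .
\]
These are decreasing intersections of nonempty subshifts, and uniqueness of
the decomposition gives $X_n=\zeta_n[X_{n+1}]$. Put
$Z_n=\zeta_0\circ\dots\circ\zeta_{n-1}$ and $Y_n=Z_n(X_n)$. Every $y\in X$ can
be written in exactly one way as
\begin{equation}\label{eq:tower}
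 y=\sigma^jZ_n(y^n),\qquad y^n\in X_n,\quad0\le j<|Z_n(y^n_0)| .
\end{equation}

\begin{lemma}\label{lem:subshift}
The compact sets $Y_n$ decrease to a single point $\bar x$. The subshift $X$
is minimal and infinite.
\end{lemma}

\begin{proof}
We have $Y_{n+1}\subset Y_n$ because $\zeta_n(X_{n+1})\subset X_n$. All the
words $Z_{n+1}(a)$ begin and end with $Z_n(\st)$, and
$\min_a|Z_n(a)|\to\infty$. So the diameter of $Y_n$ tends to zero.

Any word that occurs in $X$ occurs, for large $n$, in $Z_n(aa')$ for some
word $aa'$ of $X_n$. The word $aa'$ either lies inside a block of $\zeta_n$
or equals $\st\st$. In both cases it occurs in $\zeta_n(\zeta_{n+1}(b))$ for
every letter $b$, because $\zeta_{n+1}(b)$ contains all letters. So the given
word occurs in every point of $X$, and $X$ is minimal.

By uniqueness in \eqref{eq:tower}, the return times to $Y_n$ are at least
$\min_a|Z_n(a)|$. Hence $\bar x$ is not periodic.
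\end{proof}

\section{Renormalisation}

Fix $c$ as in Theorem~\ref{thm:sub}, and put $p=2c+2d+1$. The exponent $p$
does not depend on the order of differentiability $s$ used below.

\begin{theorem}\label{thm:step}
Let $N$ be large, let $\zeta$ be given by Theorem~\ref{thm:sub}, and let $X'$
be a subshift. Let $f$ be a cocycle over $\zeta[X']$, write
$\eps_s=\norm{f-R}_s$, and assume that $N^p\eps_1\le1$. Then there is a
$C^\infty$ diffeomorphism $h$, depending continuously on $f$ for the norm
$\norm{\cdot}_0$, such that the cocycle
\[
 f'_x=h\circ f^{(|\zeta(x_0)|)}_{\zeta(x)}\circ h^{-1},\qquad x\in X',
\]
and the numbers $\eps'_s=\norm{f'-R}_s$ satisfy
\begin{align}
 \eps'_0&\le N^p\bigl(\eps_1^2+\var_0f+e^{-N/2}\bigr)+C_sN^{p-s}\eps_s
 \qquad(s\ge d),\label{eq:low}\\
 1+\eps'_s&\le C_sN^p(1+\eps_s),\label{eq:high}\\
 \omega_s(f')&\le N^{p-s}\omega_s(f).\label{eq:var}
\end{align}
Moreover, for $x\in X'$ and $0\le j<|\zeta(x_0)|$,
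\begin{equation}\label{eq:partial}
 \bigl\lVert f^{(j)}_{\zeta(x)}\circ h^{-1}-R^{(j)}_{\zeta(x)}\bigr\rVert_s
 \le C_sN^p\eps_s .
\end{equation}
\end{theorem}

\begin{proof}
Write $f_z=R_{z_0}\circ(\id+u_z)$, so that $\norm{u_z}_s\le\eps_s$. For each
letter $a$, fix a point $z^a\in\zeta[X']$ with $z^a_0=a$, independently of
$f$. Put
\[
 v_a=P_Nu_{z^a},\qquad b=B\bv,
\]
and let $h$ be the time-one map of $b$. It depends continuously on $f$. By
Lemma~\ref{lem:smooth} and Theorem~\ref{thm:sub}(ii), we have
$\norm{\bv}_s\le C_sN^d\eps_s$ and $\norm{b}_s\le C_sN^{c+d}\eps_s$. In
particular, $\norm{\bv}_1$ and $\norm{b}_1$ are at most $1$. For $s\ge d$,
Lemma~\ref{lem:smooth} also gives
\begin{equation}\label{eq:uv}
 \norm{u_z-v_{z_0}}_0\le\var_0f+C\eps_0^2+C_sN^{d-s}\eps_s .
\end{equation}

Fix $x\in X'$, and let $a=x_0$, $w=\zeta(a)$, $\ell=|w|$ and $y=\zeta(x)$. By
\eqref{eq:factor}, we have $f'_x=R_w\circ(\id+U)$, where
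\[
 \id+U=(R_w^{-1}hR_w)\circ g_\ell\circ\dots\circ g_1\circ h^{-1},\qquad
 g_i=\id+Q_i^{-1}\cdot u_{\sigma^{i-1}y}.
\]
The $C^s$ distances from these factors to the identity add up to at most
$C_sN^{c+d}\eps_s$. For $s=1$ the sum is at most $1$, so
Lemma~\ref{lem:comp} applies to this composition and to each of its segments.
This gives \eqref{eq:partial}, and $\norm{U}_s\le C_sN^{c+d}\eps_s$. Since
$\norm{R_w-R_a}_s\le C_se^{-N/2}$, we obtain \eqref{eq:high}.

The same lemma shows that, up to an error $CN^{2c+2d}\eps_1^2$ in $C^0$, the
map $U$ equals
\[
 R_w^{-1}\cdot b+\sum_{i=1}^\ell Q_i^{-1}\cdot u_{\sigma^{i-1}y}-b .
\]
Replacing $R_w$ by $R_a$ in the first term costs at most $Ce^{-N/2}$, by
\eqref{eq:lip}. Replacing each $u_z$ by $v_{z_0}$ costs at most $N^c$ times
the right side of \eqref{eq:uv}. What remains is
\[
 R_a^{-1}\cdot B\bv+D_w\bv-B\bv,
\]
whose $C^0$ norm is at most $e^{-N/2}$ by Theorem~\ref{thm:sub}(iii). Adding
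these errors and $\norm{R_w-R_a}_0$ gives \eqref{eq:low}.

Finally, suppose that $x,x'\in X'$ agree at all positions $|i|\le m$, and put
$y'=\zeta(x')$. The blocks of $\zeta$ have a common prefix and a common
suffix, each of length at least $N$. So for $0\le j<\ell$, the sequences
$\sigma^jy$ and $\sigma^jy'$ agree at all positions $|i|\le(m+1)N$. The map
$h$ and all segments of the composition $f_y^{(\ell)}$ have Lipschitz
constant at most $C$. Changing one factor at a time, we get
\[
 \norm{f'_x-f'_{x'}}_0
 \le C\sum_{j=0}^{\ell-1}\norm{f_{\sigma^jy}-f_{\sigma^jy'}}_0
 \le CN^c\bigl((m+1)N\bigr)^{-s}\omega_s(f).
\]
This proves \eqref{eq:var}.
\end{proof}

\section{Main argument}

\subsection{Statement}

We keep assumption \eqref{eq:N} and the generators of
Section~\ref{sec:notation}. Put $r=11p$.

\begin{theorem}\label{thm:main}
If $N_0$ is large enough, the step cocycle $R$ over the subshift $X$ of
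Section~\ref{sec:subshift} has the following properties.
\begin{enumerate}
\item It is $C^r$ locally rigid.
\item If $|f-R|_r$ is small and $|f|_s<\infty$ for all $s$, then the
conjugacies $H_x$ are $C^\infty$.
\item The map $(x,\xi)\mapsto(\sigma x,R_{x_0}\xi)$ of $X\times M$ is minimal.
\item There is $\delta>0$ such that, for $|f-R|_r$ small, $H$ is the only
continuous family of continuous maps $M\to M$ that satisfies
\eqref{eq:conj} and $\norm{H-\id}_0\le\delta$.
\end{enumerate}
\end{theorem}

The criterion from the introduction follows quickly.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Theorem~\ref{thm:main} and Lemma~\ref{lem:subshift} show that (i) implies
(ii), with an infinite minimal subshift.

Conversely, without assuming \eqref{eq:N}, let $R$ be a locally rigid step
cocycle with values in $K$. Let $\varphi^t$ be the flow of a $K$-invariant
vector field. For $t\in\bR$ and large $j$, let $H$ solve \eqref{eq:conj} for
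$f_x=\varphi^{t/j}\circ R_{x_0}$. The flow commutes with $K$, so
\[
 H_{\sigma^jx}=\varphi^t\circ R^{(j)}_x\circ H_x\circ(R^{(j)}_x)^{-1}.
\]
Hence $\norm{\varphi^t-\id}_0\le2\norm{H-\id}_0$, which tends to zero as
$j\to\infty$. So $\varphi^t=\id$ for all $t$, and the vector field vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $f$ be a $C^r$ cocycle over $X$ with $|f-R|_r\le N_0^{-8p}$, and put
$f^{[0]}=f$. Given $f^{[n]}$ over $X_n=\zeta_n[X_{n+1}]$, we apply
Theorem~\ref{thm:step} with $N=N_n$. This produces a diffeomorphism $h_n$ and
a cocycle $f^{[n+1]}$ over $X_{n+1}$. Write
$\eps_{s,n}=\norm{f^{[n]}-R}_s$.

\begin{lemma}\label{lem:converge}
If $N_0$ is large enough, the construction continues for all $n$, and
\begin{equation}\label{eq:ind}
 \eps_{0,n}\le N_n^{-4p},\qquad
 \omega_r(f^{[n]})\le N_n^{-8p},\qquad
 1+\eps_{r,n}\le N_n^{3p}.
\end{equation}
Consequently $\eps_{j,n}\le CN_n^{j-4p}$ for $j\le3$.
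\end{lemma}

\begin{proof}
The bounds \eqref{eq:ind} hold for $n=0$. Assume them for $n$, and write
$N=N_n$. By \eqref{eq:interp},
\[
 \eps_{j,n}\le CN^{-4p+7pj/r}\le CN^{j-4p}\qquad(j\le3).
\]
In particular $N^p\eps_{1,n}\le1$, so Theorem~\ref{thm:step} applies. With
$s=r=11p$ it gives
\begin{align*}
 \eps_{0,n+1}&\le CN^{2-7p}+N^{-7p}+N^pe^{-N/2}+CN^{-7p}\le N^{-6p},\\
 \omega_r(f^{[n+1]})&\le N^{-18p}\le N^{-12p},\\
 1+\eps_{r,n+1}&\le CN^{4p}\le N^{9p/2}.
\end{align*}
Here we used that $p\ge3$ and that $N_0$ is large. Since $N_{n+1}=N^{3/2}$,
these are the bounds \eqref{eq:ind} for $n+1$.
\end{proof}

\begin{lemma}\label{lem:boot}
If $|f|_s<\infty$ for all $s$, then $\eps_{s,n}=O(N_n^{-\alpha})$ as
$n\to\infty$, for all $s$ and $\alpha$.
\end{lemma}

\begin{proof}
By \eqref{eq:high}, the ratio $(1+\eps_{s,n})/N_n^{3p}$ is multiplied by at
most $C_sN_n^{-p/2}$ at each step. So $\eps_{s,n}=O(N_n^{3p})$ for every $s$.
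By \eqref{eq:var}, we have $\var_0f^{[n+1]}\le N_n^{p-s}\omega_s(f)$ for all
$s\ge p$. So $\var_0f^{[n]}$ decays faster than any power of $N_n$.

Suppose that $\eps_{0,n}=O(N_n^{-\alpha})$ for some $\alpha\ge4p$. Applying
\eqref{eq:interp} with large $s$ gives $\eps_{1,n}=O(N_n^{1-\alpha})$. Then
\eqref{eq:low} with large $s$ gives
\[
 \eps_{0,n+1}=O(N_n^{p+2-2\alpha})=O(N_{n+1}^{-\alpha'}),\qquad
 \alpha'=\tfrac23(2\alpha-p-2)\ge\alpha+\tfrac23 .
\]
Starting from $\alpha=4p$, we reach every exponent. One more application of
\eqref{eq:interp} extends the decay from $\eps_{0,n}$ to each $\eps_{s,n}$.
\end{proof}

We now build the conjugacy. For $y\in X$, let $y^n$ and $j$ be as in
\eqref{eq:tower}, and define
\[
 \Phi_n^f(y)=f^{(j)}_{Z_n(y^n)}\circ h_0^{-1}\circ\dots\circ h_{n-1}^{-1}.
\]
If $\sigma y\notin Y_n$, passing from $y$ to $\sigma y$ keeps $y^n$ and
increases $j$ by one. Thus
\begin{equation}\label{eq:Phi}
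 \Phi^f_n(\sigma y)=f_y\circ\Phi^f_n(y)\qquad\text{if }\sigma y\notin Y_n .
\end{equation}
Write $y^i=\sigma^{j_i}\zeta_i(y^{i+1})$ with
$0\le j_i<|\zeta_i(y^{i+1}_0)|$, and put
\[
 \rho_i=R^{(j_i)}_{\zeta_i(y^{i+1})}\in K,\qquad
 \Psi^f_n(y)=\Phi^f_n(y)\circ(\rho_0\cdots\rho_{n-1})^{-1}.
\]
The isometries $\rho_i$ depend on $y$ but not on $f$.

\begin{lemma}\label{lem:Psi}
If $N_0$ is large enough, $\Psi^f_n(y)$ converges in $C^2$, uniformly in $y$
and $f$, to a diffeomorphism $\Psi^f(y)$. The limit is continuous in $y$, and
$\norm{\Psi^f-\Psi^R}_2\to0$ as $|f-R|_r\to0$. If $|f|_s<\infty$ for all $s$,
then $\Psi^f(y)$ is $C^\infty$.
\end{lemma}

\begin{proof}
Put $k_n=h_0^{-1}\circ\dots\circ h_{n-1}^{-1}$. By construction,
\begin{equation}\label{eq:induced}
 f^{[n]}_x=k_n^{-1}\circ f^{(|Z_n(x_0)|)}_{Z_n(x)}\circ k_n,\qquad x\in X_n .
\end{equation}
The orbit segment from $Z_{n+1}(y^{n+1})$ to $y$ consists of $j_n$ full blocks
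of $Z_n$, followed by the segment from $Z_n(y^n)$ to $y$. So
\eqref{eq:induced} gives
\[
 \Phi^f_{n+1}(y)=\Phi^f_n(y)\circ\phi_n,\qquad
 \phi_n=(f^{[n]})^{(j_n)}_{\zeta_n(y^{n+1})}\circ h_n^{-1}.
\]
Therefore $\Psi^f_n(y)=\psi_0\circ\dots\circ\psi_{n-1}$, where
\[
 \psi_i=(\rho_0\cdots\rho_{i-1})\circ\phi_i\circ\rho_i^{-1}\circ
 (\rho_0\cdots\rho_{i-1})^{-1}.
\]
By \eqref{eq:partial}, $\norm{\psi_i-\id}_s\le C_sN_i^p\eps_{s,i}$. In
particular, Lemma~\ref{lem:converge} gives
\[
 \sum_i\norm{\psi_i-\id}_3\le C\sum_iN_i^{3-3p},
\]
and this is as small as we wish if $N_0$ is large.

By Lemma~\ref{lem:comp}, all the $\Psi^f_n(y)$ then lie in a small $C^3$
neighbourhood of the identity. Also
$\norm{\Psi^f_{n+1}-\Psi^f_n}_0\le CN_n^{-3p}$. So the sequence converges
uniformly in $C^0$, and by \eqref{eq:interp} also in $C^2$. The limit is
$C^1$-close to the identity, so it is a diffeomorphism.

For fixed $n$, the map $\Psi^f_n(y)$ depends continuously on $y$ and on $f$
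in the $C^0$ norm, since the same is true of the finitely many uniformly
Lipschitz maps from which it is composed. The $C^3$ bound and
\eqref{eq:interp} upgrade this to continuity in $C^2$, which passes to the
uniform limit.

Finally, if $|f|_s<\infty$ for all $s$, then $\sum_iN_i^p\eps_{s,i}<\infty$
for all $s$ by Lemma~\ref{lem:boot}. By Lemma~\ref{lem:comp}, the
$\Psi^f_n(y)$ are then bounded in every $C^s$.
\end{proof}

These lemmas apply in particular to $f=R$.

\begin{lemma}\label{lem:minimal}
The map $(x,k)\mapsto(\sigma x,R_{x_0}k)$ of $X\times K$ is minimal.
\end{lemma}

\begin{proof}
Take $f=R$, and put $\Psi=\Psi^R(\bar x)$. At $\bar x$ all the $j_i$ vanish,
so $k_n=\Psi^R_n(\bar x)\to\Psi$. By \eqref{eq:induced} and
Lemma~\ref{lem:converge},
\[
 R_{Z_n(a)}\longrightarrow\tilde R_a:=\Psi\circ R_a\circ\Psi^{-1}.
\]
Hence $\tilde R_a\in K$, and conjugation by $\Psi$ maps $K$ into itself. An
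injective continuous endomorphism of a compact connected Lie group is onto.
So the $\tilde R_a$ generate a dense subgroup of $K$.

Let $\Omega\subset X\times K$ be a minimal set. It projects onto $X$. Right
translations by $K$ commute with the dynamics, so we may assume that
$(\bar x,1)\in\Omega$, and then
\[
 \Gamma=\{k:(\bar x,k)\in\Omega\}=\{k:\Omega k=\Omega\}
\]
is a closed subgroup.

Fix a letter $a$. For every $n$, the orbit of $\bar x$ has two consecutive
visits to $Y_n$ that are separated by the block $Z_n(a)$. So $\Omega$
contains points $(x,k)$ and $(x',R_{Z_n(a)}k)$ with $x,x'\in Y_n$. Passing to
a limit along a subsequence, we find $k$ with $k\in\Gamma$ and
$\tilde R_ak\in\Gamma$. Thus $\Gamma$ contains every $\tilde R_a$. It follows
that $\Gamma=K$ and $\Omega=X\times K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $H_y=\Psi^f(y)\circ\Psi^R(y)^{-1}$. The factors $\rho_i$ cancel, so
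\[
 H_y=\lim_{n\to\infty}\Phi^f_n(y)\circ\Phi^R_n(y)^{-1}.
\]
If $\sigma y\ne\bar x$, then $\sigma y\notin Y_n$ for large $n$. Applying
\eqref{eq:Phi} to $f$ and to $R$ gives
$H_{\sigma y}=f_y\circ H_y\circ R_{y_0}^{-1}$. An infinite minimal subshift
has no isolated points, so by continuity this holds for all $y\in X$.
Parts (i) and (ii) now follow from Lemma~\ref{lem:Psi}. Part (iii) follows
from Lemma~\ref{lem:minimal}, because $K$ acts transitively on $M$.

For (iv), let $H'$ be another solution, and put $L_x=H_x^{-1}\circ H'_x$.
Then $L_{\sigma x}\circ R_{x_0}=R_{x_0}\circ L_x$. So the continuous function
$(x,k)\mapsto k^{-1}\circ L_x\circ k$ on $X\times K$ is invariant, and it is
constant by Lemma~\ref{lem:minimal}. Thus $L_x=L$ does not depend on $x$ and
commutes with $K$. If $\delta$ and $|f-R|_r$ are small, then $L$ is uniformly
close to the identity, and $\xi\mapsto\exp_\xi^{-1}L(\xi)$ is a $K$-invariant
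vector field. This field is smooth by transitivity, so it vanishes by
\eqref{eq:N}. Hence $H'=H$.
\end{proof}

\section{Construction of persistent minimal sets}

In this section we prove Theorem~\ref{thm:diffeo}. Let $M=\bS^{n-2}$ and
$K=SO(n-1)$. Since $n\ge4$, the stabiliser of a point fixes no nonzero
tangent vector, so \eqref{eq:N} holds. Let $r$, $R$ and $X$ be as in
Theorem~\ref{thm:main}.

Let $T$ be a compactly supported smooth diffeomorphism of $\bR^2$ with an
affine Smale horseshoe whose branches are labelled by $\cA$. That is, there
are $\lambda>1$ and disjoint closed rectangles $U_a$ on which $T$ is affine
with linear part $\pm\operatorname{diag}(\lambda^{-1},\lambda)$, and for each
$x\in\cA^\bZ$ there is a unique point $z(x)$ with
$T^iz(x)\in\operatorname{int}U_{x_i}$ for all $i$. As $K$ is connected, there
is a smooth map $\mathcal R:\bR^2\to K$ that equals $R_a$ on $U_a$ and equals
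$1$ outside a compact set. Define
\[
 F(z,\xi)=(Tz,\mathcal R(z)\xi),\qquad \Lambda=z(X)\times M .
\]
The set $\Lambda$ is minimal by Theorem~\ref{thm:main}(iii). The map
$(z_1,z_2,\xi)\mapsto(z_1,e^{z_2}\xi)$ identifies $\bR^2\times M$ with an open
subset of $\bR^n$. Since $F$ is compactly supported, we can place it in a
chart of any $n$-manifold and extend it by the identity. In this section,
constants may also depend on $F$.

The spheres $\{z(x)\}\times M$ form an invariant lamination. The map $F$ is
isometric along its leaves and hyperbolic across them, so the lamination is
$r$-normally hyperbolic. The persistence theorem of Hirsch, Pugh and Shub
takes the following form here.

\begin{theorem}[{\cite[Theorems 6.1 and 6.8]{HPS}}]\label{thm:HPS}
For $G$ sufficiently $C^r$-close to $F$, there are $C^r$ maps
$\gamma_x:M\to U_{x_0}$, $x\in\cA^\bZ$, whose graphs
$W_x=\{(\gamma_x(\xi),\xi):\xi\in M\}$ satisfy $G(W_x)=W_{\sigma x}$.
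Moreover, $\sup_x\norm{\gamma_x-z(x)}_r\to0$ as $G\to F$.
\end{theorem}

The graphs are known to depend H\"older continuously on $x$ \cite{Gor,IN}. We
prove the precise statement that we need. Put $\theta=(1+\lambda^{-1})/2<1$,
and let $\eta$ be the $C^r$ distance from $G$ to $F$.

\begin{lemma}\label{lem:shadow}
Let $\eta$ be small. If $(z_i,\xi_i)$, $|i|\le m$, is an orbit segment of $G$
with $z_i\in U_{x_i}$, then $|z_0-\gamma_x(\xi_0)|\le C\theta^m$.
\end{lemma}

\begin{proof}
Put $e_i=(e_i^s,e_i^u)=z_i-\gamma_{\sigma^ix}(\xi_i)$, and use the maximum
norm on $\bR^2$. For $-m\le i<m$, let
$(z',\xi')=G(\gamma_{\sigma^ix}(\xi_i),\xi_i)$, so that
$z'=\gamma_{\sigma^{i+1}x}(\xi')$. The mean value theorem on $U_{x_i}$ gives
\[
 z_{i+1}-z'=\pm(\lambda^{-1}e_i^s,\lambda e_i^u)+O(\eta|e_i|),\qquad
 |\xi_{i+1}-\xi'|\le C\eta|e_i| .
\]
The maps $\gamma_y$ are uniformly Lipschitz, so
\[
 e_{i+1}=\pm(\lambda^{-1}e_i^s,\lambda e_i^u)+O(\eta|e_i|).
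\]
For small $\eta$ and $|i|<m$, this yields $|e_i^s|\le\theta|e_{i-1}|$ and
$|e_i^u|\le\theta\max(|e_i|,|e_{i+1}|)$. Hence
$\max_{|i|\le j}|e_i|\le\theta\max_{|i|\le j+1}|e_i|$ for $0\le j<m$. The
$e_i$ are bounded, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
Suppose that $x$ and $y$ agree at all positions $|i|\le m$. Applying
Lemma~\ref{lem:shadow} to the orbits through $W_y$ gives
$\norm{\gamma_x-\gamma_y}_0\le C\theta^m$. The graphs $W_x$ are pairwise
disjoint, since a point of $W_x$ has itinerary $x$. So
$(x,\xi)\mapsto(\gamma_x(\xi),\xi)$ is an embedding.

This embedding conjugates $G$ on $\bigcup_xW_x$ to the skew product of the
cocycle
\[
 f_x(\xi)=\operatorname{pr}_M G(\gamma_x(\xi),\xi).
\]
On $U_a\times M$ we have $\operatorname{pr}_MF(z,\xi)=R_a\xi$. Therefore
$\norm{f-R}_r\le C\eta$ and $\var_mf\le C\eta\theta^m$, so that
$|f-R|_r\le C\eta$. Restrict $f$ to $X$, let $H$ be given by
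Theorem~\ref{thm:main}, and put
\[
 \iota_G(z(x),\xi)=\bigl(\gamma_x(H_x\xi),\,H_x\xi\bigr).
\]
This is an embedding of $\Lambda$ with $G\circ\iota_G=\iota_G\circ F$. It is a
$C^2$ embedding on each sphere, and it tends to the inclusion as $G\to F$.

Let $\iota'$ be another continuous map, close to the inclusion, with
$G\circ\iota'=\iota'\circ F$. The $G$-orbit of $\iota'(z(x),\xi)$ lies in
$U_{x_i}\times M$ at every time $i$. By Lemma~\ref{lem:shadow}, this point
belongs to $W_x$. So $\iota'$ has the same form as $\iota_G$, with a solution
$H'$ of \eqref{eq:conj} that is uniformly close to the identity. By
Theorem~\ref{thm:main}(iv), $\iota'=\iota_G$. This proves (i).

For (ii), note that $G^j=\iota_G\circ F^j\circ\iota_G^{-1}$ on each sphere of
$\iota_G(\Lambda)$. The maps $F^j$ are isometries between the spheres of
$\Lambda$, and the derivatives of $\iota_G^{\pm1}$ along the spheres are
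uniformly bounded.
\end{proof}

\section{Examples}

\subsection{Spheres}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
For $d\ge2$, the action of $SO(d+1)$ on $\bS^d$ satisfies \eqref{eq:N}. A
cocycle of the form $f_x=f_{x_0}$ has $\var_mf=0$ for all $m$, so
$|f-R|_r=\max_a\norm{f_a-R_a}_r$. For H\"older cocycles, each norm
$|\cdot|_s$ is dominated by the corresponding H\"older norm. In both cases
the result follows from Theorem~\ref{thm:main}(i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Take $M=\bS^2$ and $K=SO(3)$. Among H\"older cocycles of smooth
area-preserving diffeomorphisms, those with $|f-R|_r<N_0^{-8p}$ form an open
set containing $R$. Each of them satisfies
$f_x^{(j)}=H_{\sigma^jx}\circ R_x^{(j)}\circ H_x^{-1}$. So the derivatives of
$f_x^{(j)}$ and of its inverse are bounded uniformly in $x$ and $j$.
\end{proof}

\subsection{Other homogeneous spaces}

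\begin{example}
If $K$ acts transitively, an invariant vector field vanishes either
everywhere or nowhere. By the Poincar\'e--Hopf theorem, \eqref{eq:N} then
holds whenever $M$ has nonzero Euler characteristic. So complex projective
spaces, complex Grassmannians and complex flag manifolds all carry locally
rigid isometric cocycles.
\end{example}

\begin{example}
The criterion depends on the group as well as on the manifold. The sphere
$\bS^3$ carries a locally rigid step cocycle with values in $SO(4)$. It
carries none with values in $U(2)$, because $U(2)$ preserves the vector field
generating the Hopf fibration. For the same reason, no step cocycle of
translations of a torus is locally rigid.
\end{example}

\subsection{Low regularity}

We have not tried to optimise $r$, and we do not know its least possible
value. It is larger than $1$.

\begin{example}
Let $R$ be any step cocycle of isometries, and fix $\eps>0$ small, $x\in X$,
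$\xi\in M$ and $j\ge1$. Consider the finitely many points $R_x^{(i)}\xi$ with
$0\le i<j$. Modifying each $R_a$ in small disjoint balls around them, we
obtain diffeomorphisms $f_a$ that agree with $R_a$ at these points, have
derivative $(1+\eps)DR_a$ there, and satisfy $\norm{f_a-R_a}_1\le C\eps$ with
$C$ independent of $j$. The derivative of $f_x^{(j)}$ at $\xi$ then has norm
$(1+\eps)^j$. For large $j$, this rules out a conjugacy that is $C^1$-close
to the identity. So $R$ is not $C^1$ locally rigid.
\end{example}

\end{document}
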